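\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{PROPOSITION}[section]
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{thm}{THEOREM}[section]
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title{Brownian Limit for a Tagged Particle of Arbitrary Mass in the One-Dimensional Ideal Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A point particle of mass $M$ collides elastically with an equilibrium ideal gas of unit-mass atoms on the line. We show that for every fixed $M\ne1$, light or heavy, its diffusively rescaled path converges to Brownian motion. The variance and the one-time distribution converge at a polynomial rate. With Spitzer's theorem for $M=1$, this gives the invariance principle for all masses. The proof uses space-time currents of particle number and momentum to control recollisions.
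\end{abstract}

\section{Introduction}
A particle suspended in a gas is expected to perform Brownian motion on large scales, even though only the initial state is random. The simplest mechanical system in which to test this is the one-dimensional Rayleigh gas. A tagged particle of mass $M$, the \emph{molecule}, collides elastically with \emph{atoms} of mass $1$, which do not interact with one another. An atom that has met the molecule can meet it again after an arbitrarily long time. These recollisions are the main obstacle to a limit theorem.

Let $Q(t)$ be the position of the molecule. When $M=1$ a collision only exchanges velocities, and Spitzer \cite{Sp}, building on Harris \cite{Ha}, proved convergence to Brownian motion with variance $\sqrt{2/\pi}$. If the mass grows with the time scale $T$, the limit is an Ornstein--Uhlenbeck process when $M$ is proportional to $T$ \cite{Ho}, and a Brownian motion when $T^{1/2+\epsilon}\ll M\ll T$ \cite{ST2}. For a fixed mass, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST1} proved that
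\begin{equation}\label{bounds}
\sqrt{\pi/8}\le\liminf_{t\to\infty}\frac{EQ(t)^2}{t}\le\limsup_{t\to\infty}\frac{EQ(t)^2}{t}\le\sqrt{2/\pi}.
\end{equation}
They left open whether the limit exists and whether $Q$ is asymptotically Brownian. Simulations were read first as evidence against a Gaussian limit \cite{Kh} and later as compatible with one \cite{BCF}. Central limit theorems are known for a molecule confined to an interval \cite{ET}. See \cite{BTT} for a survey and for the small mass limit.

In this paper we answer both questions for every $M\neq1$. Our starting point is the space-time current process of Kumar \cite{Ku}, which extends \cite{Se}. There the current of independent particles is indexed by a time of order $h$ and a spatial shift of order $\sqrt h$. It is controlled uniformly in both parameters, at the scale $h^{1/4}$, by writing it as a sum of independent contributions of the initial particles. We apply this idea to the free atoms and then take the shift to be the unknown displacement $Q(h)$. This expresses $Q(h)$ through incoming and outgoing currents, with an error close to $h^{1/4}$. The use of such currents, without the rate that we need, goes back to \cite{SS,ST1}.

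The past and the future of the molecule have only polylogarithmically many atoms in common, so it suffices to show that each has little influence. A coupling erases a given atom when the molecule reaches it. This bounds the influence of the atom by the variance that a Doob martingale gains at that moment. We must then show that this variance cannot concentrate at first passage times. The current identities imply that a first passage leaves an unlikely pattern in the atoms that have already escaped. The future does not depend on those atoms, and this gives a polynomial gain. Pairing forward and backward martingales is an idea of Lyons and Zheng \cite{LZ}, and steering the molecule with incoming atoms appears in \cite{GLR}.

Section \ref{sec:model} describes the model and states the result. Section \ref{sec:current} proves the current identities and section \ref{sec:passage} applies them to first passage times. The coupling is built in section \ref{sec:coupling}, where light molecules need most of the work. Sections \ref{sec:fdd} and \ref{sec:tight} treat finite dimensional distributions and tightness.

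\section{Model and results}\label{sec:model}
\subsection{The Rayleigh gas}
A state seen from the molecule is a pair $\omega=(V,\xi)$. Here $V$ is the velocity of the molecule and $\xi$ is the set of atoms $(y,v)$, with relative position $y$ and velocity $v$. We identify an atom with its free line $u\mapsto y+vu$. Under the equilibrium measure $P$, $V$ is centered Gaussian with variance $1/M$, and $\xi$ is an independent Poisson process with intensity
\[\lambda(dy\,dv)=g(v)\,dy\,dv,\qquad g(v)=(2\pi)^{-1/2}e^{-v^2/2}.\]
Other densities and temperatures follow by a change of units. Put $\theta=(M-1)/(M+1)$. Particles move freely, except that a collision between the molecule and an atom changes their velocities to
\begin{equation}\label{coll}
V'=\theta V+(1-\theta)v,\qquad v'=(1+\theta)V-\theta v.
\end{equation}

The motion is constructed one collision at a time. It \emph{breaks down} at a multiple collision or if collision times accumulate, and functionals of the motion are then set to $0$. We use the known facts that breakdown has probability zero, in both time directions, and that the flow $S_u$ of states seen from the molecule preserves $P$ (see \cite{SS,ST1} and \cite[Section 2.2]{BTT}). Time reversal and spatial reflection also preserve $P$. Let $Q(t)=\int_0^tV(u)\,du$.

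\subsection{Distributional limit}
\begin{thm}\label{main}
Let $M>0$, $M\ne1$. There is a constant $\sigma=\sigma(M)$, with $\sqrt{\pi/8}\le\sigma^2\le\sqrt{2/\pi}$, such that $T^{-1/2}Q(T\,\cdot)$ converges weakly in $C[0,\infty)$ to $\sigma W$ as $T\to\infty$, where $W$ is standard Brownian motion. Moreover, there are $c,C>0$ depending on $M$ such that for $t\ge1$,
\[\Bigl|\frac{EQ(t)^2}{t}-\sigma^2\Bigr|+\sup_x\bigl|P\{Q(t)\le x\sigma\sqrt t\}-P\{W(1)\le x\}\bigr|\le Ct^{-c}.\]
\end{thm}
{\bf Note:} No arithmetic condition on $M$ is needed. The proof does not determine the value of $\sigma(M)$.

\subsection{Notation and elementary facts}
Throughout, $t$ is large and
\[\Lambda=(\log t)^3,\qquad L=e^{\sqrt{\log t}},\qquad \mu=\min(M,1).\]
A quantity is \emph{negligible} if it is $O(t^{-m})$ for every $m$. Constants $c,C>0$ may depend on $M$ and change from line to line.

The \emph{inward velocity} of $(y,v)$ is $-v\sgn y$. An atom \emph{recedes} with speed $w$ if its inward velocity is $-w$. We use three facts repeatedly.
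\begin{enumerate}
\item[(F1)] Adding or deleting atoms whose lines miss the path of the molecule during a time interval does not change that part of the path.
\item[(F2)] An atom stays on one side of the molecule, and its inward velocity never increases.
\item[(F3)] If all atoms that collide after time $u_0$ and up to time $u$ have inward velocity at most $w$, then $|V(u)|\le\max(|V(u_0)|,w/\mu)$.
\end{enumerate}
For (F3), a left atom with $v\le w$ increases $V$, and by \eqref{coll}
\begin{equation}\label{kick}
V'\le w\quad(M>1),\qquad V'\le|\theta||V|+(1-|\theta|)w/M\quad(M<1).
\end{equation}
Right atoms are symmetric.

We also use the Mecke formula and the Poincar\'e inequality for a Poisson process \cite[Chapters 4 and 18]{LP}:
\[E\sum_{z\in\xi}f(z,\xi)=\int Ef(z,\xi+z)\,\lambda(dz),\qquad
\Var f(\xi)\le\int E|f(\xi+z)-f(\xi)|^2\lambda(dz).\]

\section{Space-time currents}\label{sec:current}
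Put $l=\log t$. If $|f|\le1$ and $f$ vanishes outside a set of $\lambda$-measure $m$, Bernstein's inequality gives, outside a negligible event,
\begin{equation}\label{bern}
\Bigl|\sum_{z\in\xi}f(z)-\int f\,d\lambda\Bigr|\le l(l+\sqrt m).
\end{equation}

\begin{lemma}\label{disp}
Let $\cR$ be the event that $|V(u)|\le\Lambda$ and $|Q(u)-Q(u')|\le\Lambda(1+\sqrt{|u-u'|})$ for all $|u|,|u'|\le t^2$. Then $P(\cR^c)$ is negligible.
\end{lemma}
\begin{proof}
Outside a negligible event, $|V(0)|\le l$ and no atom has $|v|>l$ and $|y|\le|v|t^4$. By (F3) and \eqref{coll}, up to time $2t^2$ the molecule then has speed at most $l/\mu$, and the atoms it meets have speed at most $3l/\mu$.

Fix an integer $u\in[1,2t^2]$ and let $x=4lu/\mu$. The atoms in $(Q(u),x]$ at time $u$ are exactly those that initially had $y>0$ and $y+vu\le x$. By \eqref{bern} their number is $x+O(l(l+\sqrt x))$. Apply \eqref{bern} to $S_u\omega$ and to all intervals $(0,j]$ with integer $j\le2x$. The same number is then $x-Q(u)+O(l(l+\sqrt x))$. Hence $|Q(u)|\le Cl^2\sqrt u$. Stationarity, a union bound and the speed bound finish the proof.
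\end{proof}

Let $A^+$ be the set of lines with $|y+vu|\le\Lambda(1+\sqrt{|u|})$ for some $u\in[0,t]$. Define $A^-$ in the same way with $u\in[-t^2,0]$. On $\cR$, only atoms in $A^+$ affect the path on $[0,t]$, and only atoms in $A^-$ affect it on $[-t^2,0]$. If a line lies in both sets, and the two times are $D$ apart, then $|v|D\le2\Lambda(1+\sqrt D)$ and $|y|\le\Lambda(1+\sqrt D)$. Therefore
\begin{equation}\label{overlap}
A^+\cap A^-\subset\bigl\{|y|\le2\Lambda+\Lambda\min(4\Lambda/|v|,\,2t)\bigr\},\qquad\lambda(A^+\cap A^-)\le\Lambda^3.
\end{equation}

For $L\le h\le t$ let
\[\cC=\{(y,v):\ yv<0,\ |v|\ge h^{-1/4},\ h^{0.51}\le|y|\le h|v|\},\qquad \cC^*=\{(y,-v):(y,v)\in\cC\}.\]
The incoming currents of number and momentum are
\[n=\sum_{(y,v)\in\xi\cap\cC}\sgn v,\qquad p=\sum_{(y,v)\in\xi\cap\cC}v.\]
The outgoing currents $n^*,p^*$ are the same sums over the atoms of $S_h\omega$ in $\cC^*$. The pairs $(n,p)$ and $(n^*,p^*)$ are centered and have the same law. Their fourth moments are $O(h^2)$, and
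\begin{equation}\label{moments}
En^2\sim\sqrt{2/\pi}\,h,\qquad Enp\sim h,\qquad Ep^2\sim2\sqrt{2/\pi}\,h.
\end{equation}
We note for later use that if $|y|\ge h^{0.51}$ and $|v|\ge h^{-1/4}$, then
\begin{equation}\label{far}
|y|+|v|u>3\Lambda(1+\sqrt{u+h})\quad\text{for all }u\ge0.
\end{equation}

\begin{lemma}\label{curr}
Outside a negligible event, $|n|,|p|,|n^*|,|p^*|\le h^{0.51}$ and
\[|2Q(h)-n-n^*|+|p-p^*|\le h^{0.26}.\]
\end{lemma}
\begin{proof}
Speeds above $l$ may be ignored, so \eqref{bern} gives the first assertion.

Let $E_q$ be the set of lines that meet the space-time segment from $(0,0)$ to $(h,q)$. These are the lines with $y$ between $0$ and $q-vh$. For $f=-\sgn y$ or $f=v$, consider the current
\[J_f(q)=\sum_{z\in\xi\cap E_q}f(z).\]
Its mean is $-q$ in the first case. In the second it is the odd function $m(q)=\int v|q-vh|g(v)\,dv$. The sets $E_q$ and $E_{q'}$ differ by measure at most $|q-q'|$, and $\lambda(E_0\setminus\cC)\le2h^{0.51}$. Apply \eqref{bern} at integer $q$ and between consecutive integers. Uniformly in $|q|\le2\Lambda\sqrt h$, we find that $J_f(q)-EJ_f(q)$ equals $n$ or $p$, respectively, up to $O(h^{0.256})$.

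An atom collides during $[0,h]$ exactly when its initial line meets the path. On $\cR$ the set of such lines differs from $E_{Q(h)}$ only within the strips
\[|y|\le w(v)\quad\text{and}\quad|y-Q(h)+vh|\le w(v),\qquad w(v)=\Lambda+\min(\Lambda^2/|v|,\Lambda\sqrt h).\]
By \eqref{bern}, these strips contain $O(\Lambda^3)$ atoms, uniformly in the value of $Q(h)$. Summing over the colliding atoms, we get at time $0$, up to $O(h^{0.256})$,
\[\sum(-\sgn y)=n-Q(h),\qquad\sum v=p+m(Q(h)).\]
By time reversal, the sums over the same atoms at time $h$ are $Q(h)-n^*$ and $p^*+m(Q(h))$. The first sum is conserved by (F2). The second changes by $M(V(0)-V(h))=O(\Lambda)$.
\end{proof}

\section{First passage to a line}\label{sec:passage}
\subsection{Forward and backward products}
In this section $h$ is $L$ or $t^{1/4}$. Let $n_j,p_j,n_j^*,p_j^*$ be the currents for the state $S_{jh}\omega$. Let $\cR'$ be the event that $\cR$ holds and the estimates of Lemma \ref{curr} hold for all $0\le j\le t/h$ and both values of $h$. For a line $z=(x,v)$, put
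\[Y(u)=x+vu-Q(u),\qquad Y_j=Y(jh).\]
The line is only an observer, and is not added to the gas.

Set $\ell=h^{0.6}$ and $R=h^{0.7}$. For $y\ge0$ define
\[\Psi(y)=-\log\bigl(1-e^{-(y+\ell)/R}\bigr),\qquad\varphi=-\Psi',\qquad\psi=-\varphi'=\varphi^2+\varphi/R.\]
For $y<0$ give these functions their values at $0$. We have
\begin{equation}\label{phi}
\varphi\le1/\ell,\qquad\varphi^2\le\psi\le2/\ell^2,\qquad\varphi\le R\psi,\qquad|\psi'|\le3\psi/\ell.
\end{equation}
Write $\Psi_j,\varphi_j,\psi_j$ for the values at $Y_j$, and $\langle U\rangle=U-EU$. Define
\begin{align*}
a_j&=\varphi_j\bigl(\tfrac12n_j-p_j\bigr)+\psi_j\bigl\langle\tfrac18n_j^2-\tfrac12n_jp_j\bigr\rangle,\\
a_j^*&=\varphi_{j+1}\bigl(\tfrac12n_j^*+p_j^*\bigr)-\psi_{j+1}\bigl\langle\tfrac18(n_j^*)^2+\tfrac12n_j^*p_j^*\bigr\rangle.
\end{align*}
If $Y_j$ is frozen at a value $y$, then $a_j$ is centered and has second moment at most $C_0h\psi(y)$, where $C_0\ge1$ is an absolute constant. The same holds for $a_j^*$ and $Y_{j+1}$. Let $\kappa=1/(5C_0)$ and
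\begin{align*}
Z_J&=\prod_{0\le j<J}(1+\kappa a_j+\kappa^2a_j^2)\,e^{-C_0\kappa^2h\psi_j},\\
Z_J^*&=\prod_{0\le j<J}(1+\kappa a_j^*+\kappa^2(a_j^*)^2)\,e^{-C_0\kappa^2h\psi_{j+1}}.
\end{align*}
Each factor is positive, and has mean at most $1$ when the corresponding $Y$ is frozen.

\begin{lemma}\label{product}
On $\cR'$, if $|v|\le h^{-3/4}$, $Jh\le t$ and $Y_0,\dots,Y_J\ge0$, then
\[\log(Z_JZ_J^*)\ge\kappa\Bigl(\Psi_J-\Psi_0+\frac h2\sum_{j<J}\psi_j\Bigr).\]
\end{lemma}
\begin{proof}
We drop the index $j$ from the currents. By Lemma \ref{curr},
\[Y_{j+1}-Y_j=-\tfrac12(n+n^*)+O(h^{0.26})=O(h^{0.51}).\]
By \eqref{phi}, $\psi$ varies by a factor $1+O(h^{-0.09})$ between $Y_j$ and $Y_{j+1}$. Hence
\[\varphi_{j+1}-\varphi_j=\tfrac12\psi_j(n+n^*)+O(h^{0.42}\psi_j).\]
Using $|p-p^*|\le h^{0.26}$ and $\varphi\le R\psi$, we get
\[\varphi_{j+1}p^*-\varphi_jp=\tfrac12(\psi_jnp+\psi_{j+1}n^*p^*)+O(h^{0.96}\psi_j).\]
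The trapezoidal rule gives
\begin{align*}
\Psi_{j+1}-\Psi_j&=\tfrac14(n+n^*)(\varphi_j+\varphi_{j+1})+O(h^{0.96}\psi_j)\\
&=\tfrac12(\varphi_jn+\varphi_{j+1}n^*)+\tfrac18\bigl(\psi_jn^2-\psi_{j+1}(n^*)^2\bigr)+O(h^{0.96}\psi_j).
\end{align*}
Combine these two identities and center the quadratic terms. Since $Enp\sim h$,
\[a_j+a_j^*=\Psi_{j+1}-\Psi_j+(1+o(1))h\psi_j.\]
On $\cR'$ we have $|a_j|,|a_j^*|\le1$. Now use $1+x+x^2\ge e^x$ for $|x|\le1$, and $2C_0\kappa<1/2$.
\end{proof}

\begin{lemma}\label{max}
The following hold uniformly in the line and in $a\ge1$, up to negligible errors.
\begin{enumerate}
\item[(a)] For a fixed line $z$, $P\{\max_{J\le t/h}Z_J\ge a\}\le1/a$.
\item[(b)] Let $Jh\le s\le t$. Compute $Z_J^*$ along the line that has fixed coordinates $(y,v)$ relative to the molecule at time $s$. Let $\Gamma\in[0,1]$ be a function of $(Q(u)-Q(s))_{Jh\le u\le s}$, of $V(s)$, and of the atoms of $S_s\omega$ in $A^+$. Then $E[\Gamma;\,Z_J^*\ge a]\le E\Gamma/a$.
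\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $U_j$ consist of the path on $[0,jh]$ and the pairs $(n_i,p_i)$, $i<j$. Delete the atoms of $S_{jh}\omega$ in $\cC$, run the motion backward, and recompute $U_j$. The result is independent of $(n_j,p_j)$.

On $\cR$, \eqref{far} shows that the deleted atoms miss the path on $[0,jh]$. It also shows that at the times $ih$, $i<j$, they are farther than $h|v|$ from the molecule, and so are not in $\cC$. Thus $U_j$ is unchanged on $\cR$.

Stop the product when it first reaches $a$, and cap it at $a$. By the above, its mean increases by at most $2aP(\cR^c)$ at each step. Markov's inequality gives (a).

(b) Take the factors in the order $j=J-1,\dots,0$. Now let $U_j$ consist of $(Q(u)-Q(s))_{(j+1)h\le u\le s}$, the pairs $(n_i^*,p_i^*)$ with $j<i<J$, and $\Gamma$. It determines $Y_{j+1}$. Delete the atoms of $S_{(j+1)h}\omega$ in $\cC^*$ and run the motion forward. On $\cR$, by \eqref{far}, the deleted atoms miss the path, enter no later outgoing current, and lie outside $A^+$ at time $s$. So $U_j$ is unchanged on $\cR$. Apply the same argument to $\Gamma$ times the stopped product.
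\end{proof}

\subsection{The state at a first passage time}
Fix the parameters
\[c_0=\kappa/100,\qquad b=\min(c_0,1/10)/30,\qquad\eta=t^{-b},\qquad K=\sqrt{\epsilon\log t}.\]
The constant $\epsilon=\epsilon(M)>0$ is chosen in section \ref{sec:coupling}. The results of this section hold for every $\epsilon>0$, with $c$ depending on it.

Let $\cG$ be the set of states whose backward motion is defined and satisfies $|Q(-u)|\le Ku$ for all $u\ge0$. Let $\cG_L$ be the set where this is required only for $u\le L$. Lemma \ref{disp}, applied with $t,2t,4t,\dots$, shows that $P(\cG_L\setminus\cG)$ is negligible.

The mean number of atoms with $|v|>\mu K$ and $|y|\le CL^2|v|$ is at most $t^{-c}$. So by (F3), with probability at least $1-t^{-c}$ we have $|V|\le K$ on $[-L,L^2]$. In particular $P(\cG^c)\le t^{-c}$.

Put $A=A^+\cap A^-\cap\{|v|\le K\}$. For $z=(x,v)\in A$ with $x>0$, let $\tau$ be the first positive zero of $Y$, and let
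\[\varrho=\tau\wedge\min\{s\in\eta\mathbb Z_{\ge0}:Y(s)\le2K\eta\}.\]
Write $z(s)=(Y(s),v)$ for the coordinates of the line at time $s$.

\begin{prop}\label{passage}
Outside a set of pairs $(z,\omega)$ of $\lambda\otimes P$-measure at most $t^{-c}$, the inequality $\varrho<t$ implies the following.
\begin{enumerate}
\item[(a)] $\varrho<\tau$, and both $S_\varrho\omega$ and $S_\varrho\omega+z(\varrho)$ lie in $\cG$.
\item[(b)] If $\varrho\ge\sqrt t$, then $Z_J^*\ge t^{c_0}$ for $h=t^{1/4}$ and $J=\lfloor\varrho/h\rfloor-1$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\lambda(A)\le\Lambda^3$, we may discard events of probability $t^{-c}$. So assume that $\omega\in\cR'\cap\cG$ and that $|V|\le K$ on $[0,L^2]$. We may also assume $\omega+z\in\cG$, because by the Mecke formula the exceptional measure is $E[|\xi\cap A|;\cG^c]\le t^{-c}$.

At some time $-u\le0$ the line is within $\Lambda(1+\sqrt u)$ of the origin. At time $\varrho$ it is within $1+\Lambda(1+\sqrt\varrho)$. Hence
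\begin{equation}\label{slow}
|v|\le5\Lambda/\sqrt\varrho\quad\text{if }\varrho\ge1.
\end{equation}

(a) It suffices to prove
\begin{equation}\label{calm}
|V(u)|\le K\quad\text{for }\max(0,\varrho-L)\le u\le\varrho.
\end{equation}
Indeed, if $\varrho=\tau$, then \eqref{calm} gives $Y\le2K\eta$ at the last grid time before $\tau$, which is a contradiction. Also \eqref{calm} and $\cR$ give $|Q(\varrho)-Q(u)|\le K(\varrho-u)$ on $[0,\varrho]$. Together with $\omega,\omega+z\in\cG$, this proves (a).

We need only consider $\varrho>L^2$. Take $h=L$ and $J=\lfloor\varrho/L\rfloor$. By \eqref{slow}, Lemma \ref{product} applies. By Lemma \ref{max}(a) we may assume $Z_J\le t$. For fixed $\omega$ and $j$, the map $z\mapsto z(jL)$ preserves $\lambda$. So Lemma \ref{max}(b), with $\Gamma=1$, shows that the pairs with $0\le Y_j\le t$ and $Z_j^*\ge t^3$ for some $j\le t/L$ have measure $O(1/t)$. We discard them. Since $\Psi\le\log h$, Lemma \ref{product} now gives $h\sum_{j<J}\psi_j\le C\log t$. As $\psi(\ell)\ge c/\ell^2$, at most $L$ indices $j\le J$ satisfy $Y_j\le\ell$.

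Put $w=\mu K/2$ and
\[\cD=\{(y,v):\ yv<0,\ |v|>w,\ L\le|y|\le4L|v|\},\]
so that $\lambda(\cD)\le t^{-c}$. Let $B_j$ be the event that $j$ is one of the first $L$ indices with $Y_j\le\ell$. It depends only on the path up to time $jL$. By the deletion argument of Lemma \ref{max}, it is independent of the atoms of $S_{jL}\omega$ in $\cD$, up to a negligible error. Since $\sum_j\one_{B_j}\le L$, we may assume that $S_{jL}\omega$ has no atom in $\cD$ whenever $B_j$ occurs and $jL\le t$.

Fix $u\in[\varrho-L,\varrho]$ and let $j=\lfloor u/L\rfloor-2$. On $\cR$ we have $Y_j\le\ell$, so $B_j$ occurs. Suppose an atom collides during $[u-L,u]$ with inward velocity greater than $w$. By (F2) its inward velocity exceeded $w$ at all earlier times. On $\cR$ it was therefore in $\cD$ at time $jL$. So there is no such collision.

Suppose that $V=-V_0<-K$ at some time in $[u-L,u-\Lambda^2]$. Until $V\ge-K$, only left atoms can collide, and on $\cR$ this lasts less than $\Lambda^2$. At the end of this period \eqref{kick} gives $|V|\le\max\{K,\frac12(1+|\theta|)V_0\}$. The case $V>K$ is symmetric. Since $|V|\le\Lambda$ and $\Lambda^3\le L$, the speed falls to at most $K$ before time $u$. By (F3) it stays there. This proves \eqref{calm}.

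(b) By \eqref{slow}, $|v|\le5\Lambda t^{-1/4}\le h^{-3/4}$. Lines with such a velocity and $0<x<R=t^{0.175}$ have measure at most $t^{-1/20}$, and we discard them. Then $\Psi_0\le1$. On $\cR$ we have $Y_J\le\ell$, so $\Psi_J\ge\log(R/2\ell)$. Lemma \ref{product} gives $Z_JZ_J^*\ge t^{\kappa/50}$. By Lemma \ref{max}(a) we may assume $Z_J\le t^{c_0}$, and (b) follows.
\end{proof}

\section{Coupling}\label{sec:coupling}
Call an atom \emph{fast} if its inward velocity exceeds $K$. Let $X$ be the state $\omega$ with its fast atoms deleted. The fast atoms form a Poisson process independent of $X$. Put
\[I=\lceil12/b\rceil,\qquad\eta_i=t^{-b/2^i}\quad(1\le i\le I).\]
Let $N^i$ be the set of fast atoms with $|y|<(|v|-K)\eta_i$.

We call $X$ \emph{sparse} if, for some $i\le I$, fewer than $2^i$ of its atoms lie within $\sqrt{\eta_i}$ of the molecule. If $X$ is not sparse, we can choose distinct atoms, $2^{i-1}$ of them within $\sqrt{\eta_i}$ for each $i$. Hence
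\begin{equation}\label{sparse}
P\{X\text{ is not sparse}\}\le C\prod_{i=1}^I\eta_i^{\,2^{i-2}}=Ct^{-Ib/4}\le Ct^{-3}.
\end{equation}

Fix $k$ with $|k|\le t^{-2/5}$, and for $0\le r\le t$ let $F_r=e^{\mathrm ikQ(r)}$. Define
\[H_r(X)=E[F_r\mid X],\qquad\Delta_r(X)=\sum_{i=1}^I\Var\bigl(E[F_r\mid X,N^i]\bigm|X\bigr),\qquad e(X)=P(\cR^c\mid X).\]
These are defined for every $X$ by integration over the fast atoms.

\begin{prop}\label{couple}
If $\epsilon$ is small enough, the following holds. Let $X$ be sparse. Let $\tilde X$ be obtained from $X$ by changing $V$, or by adding one atom with $|y|\le2K\eta$ and $|v|\le K$. Assume that both states have $|V|\le K$, and that for both the conditional probability of breakdown is zero. Then
\[|H_r(X)-H_r(\tilde X)|^2\le Ct^{28b}\bigl(\Delta_r(X)+\Delta_r(\tilde X)+e(X)\bigr)+t^{-c}.\]
\end{prop}

We need two lemmas about finite systems. Only here do we use $M\ne1$.

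\begin{lemma}\label{gadget}
Let the molecule be at rest at $0$. There is a configuration of at most five atoms, all with positive inward velocity, with these properties. After finitely many binary collisions the molecule is again at rest and all atoms recede with positive speed. For all nearby configurations $(z_j)$, the final line of the molecule is $\sum_jc_jz_j$, where the $c_j$ are real constants, not all zero.
\end{lemma}
\begin{proof}
A collision acts on the two lines by the linear rule \eqref{coll}. A finite sequence of binary collisions that ends with all atoms strictly receding is stable under small perturbations. So the final line is locally of the form $\sum c_jz_j$, and we need only check that it is not constant.

Define $\alpha\in(0,\pi/2)$ by $\cos\alpha=1/(1+M)$, so that $1-\theta=2\cos\alpha$. Let $\nu$ be the even integer with $|\nu-\pi/\alpha|<1$ if there is one. Otherwise $\pi/\alpha$ is an odd integer, and we let $\nu=\pi/\alpha$. In both cases $\beta=(\pi-(\nu-1)\alpha)/2$ lies in $(0,\alpha)$.

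Take a left atom $\mathsf a$ with velocity $\sin\beta$ and a right atom $\mathsf b$ with velocity $-\sin(\alpha-\beta)$, placed so that $\mathsf a$ arrives first. The molecule collides with them alternately. By \eqref{coll}, the speed of approach $w_j$ at the $j$th collision satisfies $w_{j+1}=2w_j\cos\alpha-w_{j-1}$, with $w_0=\sin(\beta-\alpha)$. Thus $w_j=\sin(\beta+(j-1)\alpha)$, as in the classical unfolding of a billiard in a wedge. Since $w_{\nu+1}<0$, there are exactly $\nu$ collisions, and $w_j=w_{\nu+1-j}$. The final velocity of the molecule is
\[2\cos\alpha\sum_{j=1}^\nu(-1)^{j-1}w_j.\]
If $\nu$ is even, this vanishes. Its derivative in $\beta$ is $2\cos\alpha\cos(\beta-\alpha/2)/\cos(\alpha/2)\ne0$, and we are done.

Let $\nu$ be odd. The value $\nu=3$ corresponds to $M=1$, so $\nu\ge5$ and $\theta<0$. Now $\beta=\alpha/2$ and the total momentum is zero. The middle collision reverses both relative velocities, hence all three velocities. So the motion is symmetric in time about that collision.

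The path of $\mathsf a$ is concave and leaves $0$ with velocity $|\theta|\sin\beta>0$. It is therefore positive between the first and last collisions, and so is the path of the molecule. The path of $\mathsf b$ is convex, so the molecule attains its maximum $x_{\max}$ at its first and last collisions with $\mathsf b$. In its last flight the molecule moves toward $0$ with some velocity $-V_1$, while $\mathsf a$ moves with velocity $-|\theta|\sin\beta$.

Interrupt this flight at the time $u_*$ when the molecule is at a small $\delta>0$. Continue the path by reflection in time about $u_*$. The corner at $u_*$ is produced by a left atom $\mathsf c$, which arrives with velocity $MV_1$ and leaves with velocity $-MV_1$. The second half of the path is produced by the time reflections of $\mathsf a$ and $\mathsf b$.

No other collisions occur. After $u_*$ the path stays in $[0,x_{\max}]$, and it stays in $[\delta,x_{\max}]$ for a time bounded below as $\delta\to0$. The atom $\mathsf b$ is beyond $x_{\max}$. The atoms $\mathsf a$ and $\mathsf c$ are to the left of $\delta$, and become negative within time $O(\delta)$. Times before $u_*$ follow by symmetry.

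Finally, translate the second half of the path slightly in space and move the corner accordingly. This path is produced by a nearby configuration and has a different final line.
\end{proof}

\begin{lemma}\label{control}
There is a rectangle $\mathcal T$ of lines with slopes in $[-1,1]$, and for each $m\ge1$ a constant $B\ge2/\mu$, with the following property. Start the molecule at $0$ with $|V|\le1$, together with at most $m$ atoms in $[-1,1]^2$. One can construct a line uniformly distributed in $\mathcal T$ and a random set $N$ of at most $27m$ further atoms such that:
\begin{enumerate}
\item[(a)] The atoms of $N$ satisfy $yv<0$, $|y|<|v|-1$ and $|v|\le B$. On the sets of any given size, the law of $N$ has Lebesgue density at most $B$.
\item[(b)] With $N$ added, $|V|\le B-1$ on $[0,1]$, or until breakdown.
\item[(c)] If there is no breakdown, then at time $1$ the molecule moves along the chosen line and every atom recedes with speed at least $2/\mu$.
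\end{enumerate}
\end{lemma}
\begin{proof}
Constants in this proof may depend on $m$. We add atoms in a bounded number of moves, and stop if the motion breaks down. At the start of a move, its atoms head toward the molecule much faster than any earlier speed. Their lines therefore miss the earlier path. They are drawn with bounded conditional density, and they first hit the molecule before time $3/4$ in a bounded region. So (a) and (b) will hold for some $B$.

The molecule is \emph{isolated} if its distance to every atom is at least a positive constant. There are two kinds of move. A \emph{shot} is a single atom, drawn uniformly from a small rectangle of lines.

A \emph{turn} applies to an isolated molecule. In its rest frame, use the configurations of Lemma \ref{gadget}, with lengths scaled down and velocities scaled up so that no old atom is met. Since some $c_j\ne0$, a positive fraction of these configurations put the final velocity into any prescribed interval, once the velocity scale is large. We draw uniformly from that fraction. A turn takes as little time and space as we wish. It leaves the molecule isolated, and its atoms recede as fast as we wish.

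We also need an observation for $M>1$. Suppose the molecule has speed $U$, much larger than that of the atoms it can meet. Each collision multiplies its velocity by about $\theta$, and sends the atom ahead at a speed greater than its own. So it strikes each atom in its way once, and its speed relative to every atom stays above $cU$. During such a run over any fixed distance, there is a time at which it is isolated.

\smallskip
\emph{Step 1: isolating the molecule with at most $m+1$ shots.} For $M>1$ one shot suffices, by the observation above.

Let $M<1$. If one side of the molecule is empty up to a distance $\delta$, a shot of large speed $U$ from the other side isolates it. Indeed, it enters the empty space at speed about $(1+|\theta|)U$, while the new atom follows at speed about $|\theta|U$.

Suppose instead that $r\ge1$ right atoms lie within $\delta$. We show that at most one shot either empties the left side or reduces $r$, in each case with a smaller constant $\delta$. Let $\gamma$ be small. If one of the $r$ atoms is farther than $\gamma\delta$, replace $\delta$ by $\gamma\delta$.

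Otherwise, put the origin of space and time at the molecule. Take $\delta$ as the unit of length, and choose the unit of velocity so large that all earlier speeds are at most $\gamma$. Shoot an atom from $[-2\gamma,-\gamma]\times[1,1+\gamma]$ and wait until time $u_0=M/8$. By (F3) the molecule moves at most $1/4$, so the other right atoms play no part.

Within time $O(\gamma)$ the new atom hits the molecule. The molecule then hits a right atom and gives it velocity $1-\theta^2+O(\gamma)$. Put $x_0=(1-\theta^2)u_0/4$. By (F2), at time $u_0$ this right atom is beyond $3x_0$, and all old left atoms are to the left of $\gamma$. If $Q(u_0)\le2x_0$, we have reduced $r$. If $Q(u_0)>2x_0$ and the new atom is at a position $x_*\le x_0$, we have emptied the left side.

It remains to exclude $x_*>x_0$. In that case the concave path of the new atom shields the molecule from the old left atoms after its first collision. The new atom, the molecule and the $r$ right atoms then form a closed system. In a closed system, with masses $m_j$ and positions $x_j$, the sums $\sum m_jx_j$ and $\sum m_jx_j^2$ evolve as they would under free motion. So at time $u_0$ they equal $u_0+O(\gamma)$ and $u_0^2+O(\gamma)$. But $x_0<x_*\le Q\le x_1$ for every right position $x_1$, and hence
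\[\Bigl(\sum m_jx_j\Bigr)^2-\sum m_jx_j^2\ge(M^2-M)Q^2+2MQx_1+2x_*x_1\ge2x_0^2.\]
This is impossible for small $\gamma$.

Taking small lengths and large speeds, we finish Step 1 before time $1/8$. There are now at most $2m+1$ atoms, which we call \emph{listed}. They lie in $[-2,2]$ and have speeds at most a constant $S$.

\smallskip
\emph{Step 2: expelling the listed atoms.} Let $\Theta\ge2/\mu$ be a large constant depending only on $M$. Choose constants $U_1\gg U_2\gg\dots\gg U_{2m+1}\gg\max(S,\Theta)$.

In round $j$, choose a side that contains a listed atom not yet struck in this step. By a turn, send the molecule toward that side with speed in $[U_j,2U_j]$. It cannot catch the atoms of the turns, or the atoms struck in earlier rounds. So it strikes a new listed atom within time $C/U_j$, and that atom then recedes with speed at least $cU_j$.

If $M<1$, the molecule rebounds with speed at least $|\theta|U_j/2$ into the empty space behind it, and is soon isolated again. If $M>1$, we continue the run until it is isolated, using the observation above.

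After at most $2m+1$ rounds all atoms recede with speed at least $\Theta$. One more turn makes $|V|\le1$. All this ends before time $1/4$, with the molecule in $[-5,5]$.

\smallskip
\emph{Step 3: landing.} At time $1/2$ the molecule is in $[-6,6]$ and all atoms are at distance at least $(\Theta-1)/4$. Let $x_f$ be the final position in Lemma \ref{gadget}, and let $D$ be a large constant depending only on $M$. Let $\mathcal T$ consist of the lines with slope in $[-1,1]$ whose position at time $1/2$ lies in $Dx_f+[-1,1]$.

Use Lemma \ref{gadget} once more, with length scale $D$ and a very large velocity scale. If $\Theta$ was chosen large enough, no old atom is met. Pick $j$ with $c_j\neq0$. Draw the target uniformly from $\mathcal T$ and the atoms other than $z_j$ uniformly from a small neighborhood. Then solve for $z_j$ so that the final line is the target. For large $D$ the solution lies in the neighborhood allowed by Lemma \ref{gadget}, and the joint density is bounded.

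We have used at most $(m+1)+5(2m+1)+10\le27m$ atoms.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{couple}}]
Choose $i$ as in the definition of sparse. Put $m=2^i$ and take $B$ from Lemma \ref{control}. Consider the $m+1$ disjoint shells
\[K'<\max(|y|/\eta_i,|v|)\le BK',\qquad K'=2KB^j,\quad0\le j\le m.\]
They all lie within distance $\sqrt{\eta_i}$ of the molecule. So one of them contains no atom of $X$ or $\tilde X$. Fix its $K'$, and use $\eta_i$ and $K'$ as the units of time and velocity.

Apply Lemma \ref{control} to the atoms inside the shell, for both states, with the same target line. This gives sets $N$ and $\tilde N$. The atoms outside the shell are common to the two states. Each is either farther than $B$, with inward velocity at most $1/2$, or recedes faster than $B$. So none of them is met during the construction.

Return to the original units. By part (a) of the lemma, the laws of $N$ and $\tilde N$ have densities with respect to the law of $N^i$ bounded by
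\[C\bigl(\eta_i\,g(BK')\bigr)^{-27m}=Ct^{27b}g(BK')^{-27m}\le t^{28b}.\]
The last inequality holds for all $i\le I$ once $\epsilon$ is small enough. This fixes $\epsilon$.

Add to both systems the same independent Poisson sample of the remaining fast atoms. Call the resulting states $\omega'$ and $\tilde\omega'$. Almost surely neither breaks down, by the density bound. That bound and the Schwarz inequality also give
\[|EF_r(\omega')-H_r(X)|^2\le t^{28b}\Delta_r(X),\qquad|EF_r(\tilde\omega')-H_r(\tilde X)|^2\le t^{28b}\Delta_r(\tilde X).\]

With probability at least $1-t^{-c}$, no remaining fast line meets the cone $|q|\le BK'u$, $0\le u\le L$. On this event, at time $\eta_i$ the two molecules move along the same line, and the systems differ only in atoms that recede with speed at least $2K'/\mu$. By (F3) the molecules have speed at most $K'/\mu$ on $[\eta_i,L]$, so they do not catch these atoms. At times $u\ge L$ these atoms are farther than $\Lambda(1+\sqrt u)$ from the origin.

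If also $\omega'\in\cR$, the two paths therefore agree on $[\eta_i,t]$, by (F1). Before time $\eta_i$ both stay in $[-1,1]$. Since $P\{\omega'\notin\cR\}\le t^{28b}e(X)$,
\[E|F_r(\omega')-F_r(\tilde\omega')|^2\le t^{-c}+4t^{28b}e(X).\]
The proposition follows.
\end{proof}

\section{Weak convergence of finite dimensional distributions}\label{sec:fdd}
The main estimate says that the future displacement is nearly independent of the past.

\begin{prop}\label{indep}
Let $|k|\le t^{-2/5}$, and let $G$ be a function of $(Q(u))_{-t^2\le u\le0}$ with $|G|\le1$. Then
\[\bigl|E[Ge^{\mathrm ikQ(t)}]-EG\,Ee^{\mathrm ikQ(t)}\bigr|\le Ct^{-c}.\]
\end{prop}

Write $X_s$ and $N_s^i$ for $X$ and $N^i$ evaluated at $S_s\omega$. The backward line of a fast atom misses the cone $|q|\le Ku$. By (F1), the event $\{S_s\omega\in\cG\}$ is therefore determined by $X_s$. On this event the fast atoms at time $s$ have never collided, and at time $u\le s$ each was fast and farther than $(|v|-K)(s-u)$ from the molecule. Hence
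\begin{equation}\label{past}
\begin{gathered}
\text{on }\{S_s\omega\in\cG\},\ X_s\text{ determines the path up to time }s,\\
\text{all }X_u\text{ with }u\le s,\text{ and all }N_u^i\text{ with }u\le s-\eta_i.
\end{gathered}
\end{equation}
Below, sums over $s$ run over $\eta\mathbb Z_{\ge0}$.

\begin{lemma}\label{bessel}
Let $d_s=E[\one_\cG\Delta_{t-s}(X)]$. Then
\[\sum_{s<t}d_s\le Ct^b,\qquad\sum_{s<\sqrt t}d_s\le t^{b-1/10}.\]
\end{lemma}
\begin{proof}
Fix $i$. Split $\eta\mathbb Z$ into $\lceil\eta_i/\eta\rceil\le2t^b$ arithmetic progressions with spacing at least $\eta_i$. Along one of them, let $\cH_s$ be generated by the $X_u$ with $u\le s$ and the $N_u^i$ with $u<s$. Put
\[D_s=E[F_t\mid\cH_s,N_s^i]-E[F_t\mid\cH_s].\]
The $D_s$ are increments of one martingale over disjoint steps, so $\sum_s E|D_s|^2\le1$. We have $F_t=e^{\mathrm ikQ(s)}F_{t-s}\circ S_s$. By \eqref{past} and stationarity, $E[|D_s|^2;S_s\omega\in\cG]$ is exactly the $i$th term of $d_s$. This proves the first bound.

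Let $s_0$ and $s_1$ be the first points of the progression in $[0,\infty)$ and in $[\sqrt t,\infty)$. The filtration is stationary, so
\begin{align*}
\sum_{s_0\le s<s_1}E|D_s|^2&\le\|E[F_t\mid\cH_{s_1}]\|_2^2-\|E[F_t\circ S_{s_1-s_0}\mid\cH_{s_1}]\|_2^2\\
&\le2\|F_t-F_t\circ S_{s_1-s_0}\|_2\le4|k|\,\|Q(s_1-s_0)\|_2.
\end{align*}
By Lemma \ref{disp} this is at most $C\Lambda t^{-3/20}$, which proves the second bound.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{indep}}]
\emph{Step 1: reduction to single atoms.} By \eqref{overlap}, $\lambda((A^+\cap A^-)\setminus A)\le t^{-c}$. So, except with probability $t^{-c}$, we can compute $G$ from $V$ and the atoms in $A\cup(A^-\setminus A^+)$, and $F_t$ from $V$ and the atoms in $A\cup(A^+\setminus A^-)$. These two versions are conditionally independent given $V$ and $\xi\cap A$. It therefore suffices to bound $\Var E[F_t\mid V,\xi\cap A]$ by $Ct^{-c}$.

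By the Poincar\'e and Jensen inequalities, this variance is at most
\begin{equation}\label{poinc}
E|H_t(X)-H_t(\tilde X)|^2+\int_AE|H_t(X+z)-H_t(X)|^2\lambda(dz),
\end{equation}
where $\tilde X$ is $X$ with $V$ resampled. With probability at least $1-t^{-c}$, both $X$ and $\tilde X$ are sparse and lie in $\cG$. By Proposition \ref{couple} and Lemma \ref{bessel}, the first term is at most $Ct^{28b}d_0+t^{-c}\le Ct^{-c}$.

\smallskip
\emph{Step 2: waiting for the atom.} By reflection it is enough to integrate over $z=(x,v)$ with $x>0$. If $\varrho\ge t$, then $F_t(\omega+z)=F_t(\omega)$.

For $s<t$ let $\mathcal E_s=\{\varrho=s<\tau,\ S_s\omega\in\cG\}$. By \eqref{past}, this event is determined by $X_s$, and on it $X_s$ determines $X$ and $Q(s)$. Also $S_s(\omega+z)=S_s\omega+z(s)$ on $\mathcal E_s$. Conditioning on $X_s$ gives
\[E\bigl[(F_t(\omega+z)-F_t(\omega))\one_{\mathcal E_s}\bigm|X\bigr]
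=E\bigl[e^{\mathrm ikQ(s)}\bigl(H_{t-s}(X_s+z(s))-H_{t-s}(X_s)\bigr)\one_{\mathcal E_s}\bigm|X\bigr].\]
The events $\mathcal E_s$ are disjoint. By Jensen's inequality and Proposition \ref{passage}(a), the integral in \eqref{poinc} is at most
\[t^{-c}+C\int_{A\cap\{x>0\}}\sum_{s<t}E\bigl[|H_{t-s}(X_s+z(s))-H_{t-s}(X_s)|^2;\,\mathcal E_s\bigr]\lambda(dz).\]

At a further cost of $t^{-c}$, we may impose the conclusions of Proposition \ref{passage} and, by \eqref{sparse}, assume that $X_s$ is sparse. Then Proposition \ref{couple} applies. Its hypothesis on breakdown holds almost everywhere, by the Mecke formula. Its term $t^{-c}$ is incurred only once for each $z$, and its term $e(X_s)$ contributes a negligible amount.

Now change variables from $z$ to $z'=z(s)$. This preserves $\lambda$, and $z'$ lies in $\cB=(0,2K\eta]\times[-K,K]$. The integral in \eqref{poinc} is thus at most
\begin{equation}\label{total}
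t^{-c}+Ct^{28b}\sum_{s<t}T_s,\qquad
T_s=\int_\cB E\bigl[\Delta_{t-s}(X_s)+\Delta_{t-s}(X_s+z');\,\mathcal E_s'\bigr]\lambda(dz').
\end{equation}
For $s<\sqrt t$, $\mathcal E_s'$ is the event that $S_s\omega$ and $S_s\omega+z'$ both lie in $\cG_L$. For $s\ge\sqrt t$, it is $\mathcal E_s''\cap\{Z_J^*\ge t^{c_0}\}$, where $h=t^{1/4}$, $J=\lfloor s/h\rfloor-1$, and
\[\mathcal E_s''=\{S_s\omega\in\cG_L,\text{ and the line }z'\text{ misses the path during }[s-L,s]\}.\]
On $\mathcal E_s''$, too, both states lie in $\cG_L$.

\smallskip
\emph{Step 3: bounding $T_s$.} Outside a negligible event $|\xi\cap\cB|\le\Lambda$. So the Mecke formula gives, up to a negligible error,
\begin{equation}\label{mecke}
\int_\cB E\bigl[\one_{\cG_L}(\omega)\Delta_{t-s}(X)+\one_{\cG_L}(\omega+z')\Delta_{t-s}(X+z')\bigr]\lambda(dz')\le2\Lambda d_s.
\end{equation}
This bounds $T_s$ for $s<\sqrt t$.

Let $s\ge\sqrt t$. Define $\hat\Delta_r$ like $\Delta_r$, but compute $F_r$ from $V$ and the atoms in $A^+$ only. On $\cR$ this does not change $F_r$, so $E|\Delta_r-\hat\Delta_r|$ is negligible. By the Mecke formula, the same is true after adding $z'$ and integrating over $\cB$. For fixed $z'$, the variable
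\[\Gamma=\frac1{2I}\,\one_{\mathcal E_s''}\bigl(\hat\Delta_{t-s}(X_s)+\hat\Delta_{t-s}(X_s+z')\bigr)\]
satisfies the hypothesis of Lemma \ref{max}(b), because $s-L\ge Jh$. That lemma and \eqref{mecke} give $T_s\le2\Lambda t^{-c_0}d_s$, up to a negligible error.

By Lemma \ref{bessel}, \eqref{total} is at most
\[t^{-c}+C\Lambda t^{29b}(t^{-1/10}+t^{-c_0}).\]
By the choice of $b$, this is at most $Ct^{-c}$.
\end{proof}

We now deduce the limit laws. Lemma \ref{curr} with $h=t$, and the bound $|Q(t)|\le\int_0^t|V|$ on the exceptional event, give
\begin{equation}\label{L4}
\|2Q(t)-n-n^*\|_4+\|p-p^*\|_4=O(t^{0.26}).
\end{equation}
In particular $EQ(u)^4\le Cu^2$ for large $u$. For bounded $u$ we have $EQ(u)^4\le u^4EV^4$. Thus
\begin{equation}\label{fourth}
EQ(u)^4\le Cu^2\quad\text{for all }u\ge0.
\end{equation}

\begin{lemma}\label{variance}
There is a $\sigma$ with $\sqrt{\pi/8}\le\sigma^2\le\sqrt{2/\pi}$ such that $|EQ(t)^2-\sigma^2t|\le Ct^{1-c}$.
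\end{lemma}
\begin{proof}
Let $0\le s\le t$. Let $c_1$ be the exponent in Proposition \ref{indep}, and put $\delta=c_1/3$. Apply the proposition with $k=t^{-1/2-\delta}$, and with $G$ equal to $Q(-s)/(2\Lambda\sqrt t)$ truncated to $[-1,1]$. By symmetry $EG=0$. Since $|x-k^{-1}\sin kx|\le k^2|x|^3$,
\[|E[Q(-s)Q(t)]|\le C\Lambda t\,(t^{\delta-c_1}+t^{-2\delta})\le Ct^{1-c}.\]
So $f(u)=EQ(u)^2$ satisfies $|f(t+s)-f(t)-f(s)|\le Ct^{1-c}$. It follows that $\lim_j2^{-j}f(2^jt)$ exists and is within $Ct^{1-c}$ of $f(t)$. The limit is additive and nonnegative, hence of the form $\sigma^2t$.

The bounds on $\sigma^2$ are \eqref{bounds}. They also follow from \eqref{moments} and \eqref{L4}, which give $\|Q(t)\|_2\le\|n\|_2+o(\sqrt t)$ and $E[Q(t)p]\sim t$.
\end{proof}

\begin{lemma}\label{clt}
There is a $\delta'>0$ such that, for $|a|\le t^{\delta'}$,
\[\bigl|Ee^{\mathrm iaQ(t)/\sqrt t}-e^{-\sigma^2a^2/2}\bigr|\le Ct^{-c}.\]
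\end{lemma}
\begin{proof}
Let $\chi_u(k)=Ee^{\mathrm ikQ(u)}$. By Proposition \ref{indep} and stationarity, $|\chi_{2u}(k)-\chi_u(k)^2|\le Cu^{-c_1}$ for $|k|\le u^{-2/5}$. Let $\delta>0$ be small, let $m\in[t^\delta,2t^\delta)$ be a power of $2$, and put $u=t/m$. Iterating,
\[|\chi_t(k)-\chi_u(k)^m|\le Cmu^{-c_1}\le Ct^{-c}\quad\text{for }|k|\le t^{-2/5}.\]
By symmetry, \eqref{fourth} and Lemma \ref{variance},
\[\chi_u(a/\sqrt t)=1-\frac{\sigma^2a^2}{2m}+O\Bigl(\frac{a^2u^{-c}}{m}+\frac{a^4}{m^2}\Bigr).\]
Raise this to the power $m$ and take $\delta'$ small.
\end{proof}

\begin{prop}\label{fdd}
The finite dimensional distributions of $T^{-1/2}Q(T\,\cdot)$ converge to those of $\sigma W$.
\end{prop}
\begin{proof}
Fix $0=t_0<t_1<\dots<t_m$, and consider the joint characteristic function of the $m$ rescaled increments. Shift time by $Tt_{m-1}$ and apply Proposition \ref{indep} with $t=T(t_m-t_{m-1})$. The last increment factors off with an error that tends to $0$. Lemma \ref{clt} and induction on $m$ finish the proof.
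\end{proof}

\section{Tightness and completion of proof of Theorem \ref{main}}\label{sec:tight}
By \eqref{fourth} and stationarity,
\[E\bigl|T^{-1/2}(Q(Tu)-Q(Tu'))\bigr|^4\le C|u-u'|^2\]
for all $T>0$ and $u,u'\ge0$. Kolmogorov's criterion gives tightness in $C[0,\infty)$. With Proposition \ref{fdd}, this proves the weak convergence.

The rate for the variance is Lemma \ref{variance}. For the distribution function, apply Esseen's smoothing inequality on $|a|\le t^{\delta'}$. Bound the difference of the characteristic functions by $Ca^2$ when $|a|\le1/t$, and by Lemma \ref{clt} otherwise. The resulting error is $O(t^{-c}\log t+t^{-\delta'})$. This proves the stated estimate for large $t$, and enlarging $C$ extends it to all $t\ge1$. \qed

\end{document}
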